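\documentclass[oneside,reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Uniqueness of vortex pairs]{Uniqueness and nondegeneracy of vortex pairs for the planar Euler equations, from concentrated to touching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A travelling \emph{vortex pair} of the $2d$ Euler equation with a power vorticity function is a nonzero solution of
$$-\Delta\Psi=\ve^{-2}(\Psi-cx_2-\kappa)_+^\gamma\quad\text{in }\{x_2>0\}$$
which vanishes on the boundary and at infinity. We prove that for all $\gamma\ge1$, $\ve>0$, $c>0$ and $\kappa\ge0$ there is exactly one pair up to translation, and that it is nondegenerate with Morse index one. No smallness or variational hypothesis is made. Thus the concentrated pairs of D\'avila, del Pino, Musso and Parmeshwar lie on a single curve which ends at a touching dipole. For concentrated pairs we show that the speed is given by a convergent series in $\ve^2$, and we compute its first correction, which is of order $\ve^4$.
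\end{abstract}

\maketitle

\section{Introduction}

The vorticity $\omega$ and the stream function $\Psi$ of an ideal fluid filling the plane evolve according to
\begin{equation}\label{euler}
\omega_t+\nabla^\perp\Psi\cdot\nabla\omega=0,\qquad -\Delta\Psi=\omega\qquad\text{in }\R^2\times(0,\infty),
\end{equation}
where $\nabla^\perp\Psi=(\Psi_{x_2},-\Psi_{x_1})$. Two point vortices of masses $\pm M$ placed at $(0,\pm q)$ travel horizontally with speed $M/4\pi q$. Regular versions of this motion come from the stream function method. Given $\gamma\ge1$, $\ve>0$, a speed $c>0$ and a flux constant $\kappa\ge0$, we look for a nonzero $\Psi\in C^2(\R^2_+)\cap C(\overline{\R^2_+})$, $\R^2_+=\{x_2>0\}$, such that
\begin{equation}\label{main}
\left\{\begin{aligned}
-\Delta\Psi&=\ve^{-2}(\Psi-cx_2-\kappa)_+^\gamma&&\text{in }\R^2_+,\\
\Psi&=0&&\text{on }\{x_2=0\},\\
\Psi&\to0&&\text{as }|x|\to\infty .
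\end{aligned}\right.
\end{equation}
After odd reflection in $x_2$, $\Psi(x-cte_1)$ solves \eqref{euler}. We call $\Psi$ a \emph{vortex pair}. With $\omega=-\Delta\Psi$, its \emph{core} is $\{\omega>0\}$, its \emph{mass} is $M=\int_{\R^2_+}\omega$ and its \emph{impulse} is $P=\int_{\R^2_+}x_2\omega$.

\medskip
Variational constructions of pairs go back to Norbury \cite{Nor}; see \cite{SV} for concentrated ones. D\'avila, del Pino, Musso and Parmeshwar \cite{DDMP} used a Lyapunov--Schmidt reduction for $\gamma>3$ and small $\ve$. They found a pair concentrated near $(0,\pm q)$ which is $C^2$ in $q$, and whose speed is within $O(\ve^2)$ of the point vortex speed. The cut-offs in their nonlinearity are inactive, so their solutions satisfy \eqref{main}. At the other extreme, $\kappa=0$, the two cores touch. For $\gamma=1$ this is the explicit Chaplygin--Lamb dipole, and for general $\gamma$ such \emph{Sadovskii vortices} were obtained as energy maximisers in \cite{ACJSW}.

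\medskip
To our knowledge, uniqueness has so far been available only near explicit configurations. Burton \cite{Bur} proved it for the Chaplygin--Lamb dipole, and Cao, Qin, Zhan and Zou \cite{CQZZ} for concentrated vortex patches. For $\gamma=1$, Abe, Jeong, Qin and Zhan \cite{AJQZ} proved uniqueness of maximisers near the Chaplygin--Lamb dipole and at large impulse, and left the intermediate range open. Uniqueness of the Sadovskii maximisers for $\gamma\neq1$ is posed as an open problem in \cite{ACJSW,QSW}. For patches, a global continuation from point vortices is given in \cite{GH}, and a computer-assisted proof of nondegeneracy of a Sadovskii patch in \cite{DMW}.

\medskip
Our main result describes all solutions of \eqref{main}.

\begin{theorem}\label{T1}
Let $\gamma\ge1$, $\ve>0$, $c>0$ and $\kappa\ge0$.
\begin{enumerate}
\item[(a)] Problem \eqref{main} has exactly one nonzero solution $\Psi$ which is even in $x_1$. Every nonzero solution is a horizontal translate of $\Psi$.
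\item[(b)] Let $V=\gamma\ve^{-2}(\Psi-cx_2-\kappa)^{\gamma-1}$ on the core and $V=0$ elsewhere. The form $\int|\nabla\phi|^2-V\phi^2$ on $\dot H^1_0(\R^2_+)$ has Morse index one, and its kernel is spanned by $\partial_{x_1}\Psi$.
\item[(c)] The function $\Psi-cx_2$ has exactly one critical point in $\R^2_+$. The core is bounded and connected, and its closure meets $\{x_2=0\}$ if and only if $\kappa=0$.
\item[(d)] The map $\kappa\mapsto\Psi\in L^\infty(\R^2_+)$ is $C^1$ on $[0,\infty)$, and it is $C^j$ for every integer $j<\gamma$.
\end{enumerate}
\end{theorem}

To describe the concentrated end of this curve, let $\Gamma$ be the radial solution of
$$\Delta\Gamma+\Gamma_+^\gamma=0\quad\text{in }\R^2,\qquad\Gamma(0)=1 .$$
It is decreasing, it vanishes at a radius $R$, and $\Gamma=-m\log(r/R)$ for $r\ge R$, where $2\pi m=\int\Gamma_+^\gamma$. For $\gamma>1$ it is a rescaling of the profile in \cite{DDMP}. Put $V_0=\gamma\Gamma^{\gamma-1}1_{\{r<R\}}$. We will see that there are a unique $\zeta$, regular at $r=0$, and a number $\Lambda>0$ with
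\begin{equation}\label{zeta}
\zeta''+\frac{\zeta'}r-\frac{4\zeta}{r^2}+V_0\zeta=0,\qquad \zeta=r^2+\Lambda r^{-2}\quad\text{for }r\ge R .
\end{equation}

\begin{theorem}\label{T2}
Let $\gamma\ge1$. There are $\delta_0,C>0$ and a function $\mathcal C$, real analytic near $0$, with the following properties. If $\ve,q>0$ and $\delta=\ve/q<\delta_0$, there is a pair with mass $2\pi m$, centre of vorticity $(0,q)$ and
$$c=\frac m{2q}\,\mathcal C(\delta^2)=\frac m{2q}\Big(1-\frac\Lambda8\delta^4+O(\delta^6)\Big),\qquad \kappa=m\log\frac{2q}{R\ve}-cq+O(\delta^4).$$
Setting $q'=q/\ve$ and $g=c-m/2q$, we have
\begin{equation}\label{gb}
|\partial_{q'}^jg|\le C^{j+1}j!\,q^{-1}\delta^{4+j}\qquad\text{for all }j\ge0 .
\end{equation}
The stream function has the form
$$\Psi(x)=\Gamma\Big(\frac{x-qe_2}\ve\Big)-\Gamma\Big(\frac{x+qe_2}\ve\Big)+\psi_{q'}\Big(\frac x\ve\Big),\qquad\|\psi_{q'}\|_{L^\infty}\le C\delta^2 .$$
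If $\gamma>2$, the same bound holds for $\partial_{q'}\psi_{q'}$ and $\partial_{q'}^2\psi_{q'}$.
\end{theorem}

The corresponding bound in \cite{DDMP} is $|\partial^j_{q'}g|\le C\ve^{2+j}$ for $j\le2$ and $\gamma>3$. There the parameters are fixed by an orthogonality condition, while we prescribe the mass and the centre of vorticity. Speed corrections of fourth order were computed earlier for patches \cite{HH} and for viscous dipoles \cite{DG}.

\begin{corollary}\label{C}
\begin{enumerate}
\item[(a)] Let $1\le\gamma\le3$. There is $d_*>0$ such that, given $\ve,M,P>0$, a pair with mass $M$ and impulse $P$ exists for some $c>0$, $\kappa\ge0$ if and only if $PM^{(\gamma-3)/2}\ge d_*\ve$. It is unique up to translation.
\item[(b)] For all $\lambda,\mu,\nu>0$, the maximiser of $E(\omega)-\frac1{2\lambda}\|\omega\|_{L^2}^2$ among $\omega\ge0$ on $\R^2_+$ with impulse $\mu$ and mass at most $\nu$ is unique up to translation. Here $E$ is the kinetic energy.
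\item[(c)] For $1<p\le2$, the maximiser of $E$ among $\omega\ge0$ on $\R^2_+$ with unit impulse and unit $L^p$ norm is unique up to translation.
\end{enumerate}
\end{corollary}

Part (b) closes the range left open in \cite{AJQZ}, and part (c) answers the question of \cite{ACJSW,QSW} for $p\le2$. In both cases the known stability of the set of maximisers \cite{AC,ACJSW} becomes orbital stability of a single travelling wave. We do not treat $0\le\gamma<1$, which includes patches, and we do not know whether (a) holds for $\gamma>3$.

\medskip
The paper is organised as follows. In Section \ref{S2} we compare an arbitrary pair with the radial solutions by means of a Hopf differential. This device is taken from Mira's work on overdetermined problems \cite{Mira}. Here it gives a concavity property along the axis of symmetry.

\medskip
Section \ref{S3} proves nondegeneracy. As in Lin \cite{Lin}, we play the nodal structure of a second eigenfunction against identities coming from translations and dilations. Since the Morse index is not known in advance, we deform the boundary condition on the axis from Neumann to Dirichlet, and show that the second eigenvalue never crosses the critical value. The deformation was suggested by Connelly's argument for convex polygons \cite{Con}. Index one and uniqueness for all solutions were recently obtained for the Lane--Emden problem in bounded convex planar domains \cite{BCDT,CLPZZ}; those results are not used here.

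\medskip
In Section \ref{S4} we prove compactness and continue in $(\gamma,\kappa)$ to the Chaplygin--Lamb dipole. Section \ref{S5} contains the proofs of Theorem \ref{T2} and Corollary \ref{C}.

\section{The Shape of a Vortex Pair}\label{S2}

\subsection{Normalisation and Symmetry}
Throughout, $\beta=(\gamma-1)/2\ge0$ and $f(t)=t_+^\gamma$. The substitution
\begin{equation}\label{scale}
\Psi(x)=\mu\,\psi(\mu^\beta x/\ve),\qquad \mu^{1+\beta}=c\ve,
\end{equation}
reduces \eqref{main} to the case $\ve=c=1$, with $\kappa$ replaced by $\kappa/\mu$. So we study nonzero solutions of
\begin{equation}\label{P}
-\Delta\psi=f(u),\qquad u=\psi-x_2-\kappa,
\end{equation}
vanishing on $\{x_2=0\}$ and at infinity. Subscripts $1,2$ on functions denote partial derivatives, $(r,\vt)$ are polar coordinates, and $Q=\{x_1>0,\ x_2>0\}$ has outer normal $n$. We call $\{x_2=0\}$ the \emph{wall} and $\{x_1=0,\ x_2\geq0\}$ the \emph{axis}.

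Gradient estimates give $\nabla\psi\to0$ at infinity, so the core is bounded. Hence $\psi=G\omega$, where $\omega=f(u)$ and $G$ is the Dirichlet Green operator of $\R^2_+$. The odd extension of $\omega$ is Lipschitz, so $\psi\in W^{3,p}_{\rm loc}(\overline{\R^2_+})$ for all $p<\infty$. Let $V=f'(u)$, with $V=0$ where $u\le0$, and let $L=\Delta+V$.

\begin{lemma}\label{sym}
After a translation, $\psi$ is even in $x_1$, and $w=-u_1$ satisfies
$$w>0\ \text{ in }Q,\qquad w=0\ \text{ on }\partial Q,\qquad\partial_nw<0\ \text{ on }\partial Q\setminus\{0\}.$$
The wall velocity $v(x_1)=\psi_2(x_1,0)$ decreases strictly on $[0,\infty)$ from a value $v_0>2$ to $0$.
\end{lemma}

\begin{proof}
We use moving planes. On $\Pi_t=\{x_1>t,\ x_2>0\}$ let $z_t(x)=\psi(2t-x_1,x_2)-\psi(x)$, and let $A_t$ be the part of the core in $\Pi_t$ where $z_t<0$. The Green function of $\Pi_t$ is positive and smaller than that of $\R^2_+$, and $f$ is nondecreasing and locally Lipschitz. Therefore
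$$\|(z_t)_-\|_\infty\le C\|G1_{A_t}\|_\infty\|(z_t)_-\|_\infty,$$
so $z_t\ge0$ whenever $|A_t|$ is small. If $z_t\ge0$, then $z_t$ is superharmonic, hence positive or identically zero. In the first case $|A_{t'}|$ is small for $t'$ near $t$. Lowering $t$ from $+\infty$, we reach a value with $z_t\equiv0$, which we take to be $0$. Then $w\ge0$ and $-\Delta w=Vw\ge0$ in $Q$, and the statements on $w$ follow from Hopf's lemma. In particular $v'=\partial_nw<0$.

Since $u\le0$ on the wall, $\int\omega u_2=0$, that is, $\int\omega\psi_2=M$. Integration by parts gives $\int\omega\psi_2=\frac12\int_\R v^2$ and $M=\int_\R v$. Thus $\int_\R v(v-2)=0$, and $v_0>2$.
\end{proof}

The inequality $v_0>2$ is the central speed estimate of \cite{CJS,ACJSW}. From now on $\psi$ is even. Note that $\{u=0\}$ has measure zero, that $u_{11}<0$ on the axis away from the origin, and that
\begin{equation}\label{far}
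\psi=\frac P\pi\frac{\sin\vt}r+O(r^{-3})\qquad\text{as }r\to\infty,
\end{equation}
an expansion which may be differentiated.

\subsection{The Radial Solutions}
The functions $U_\mu(r)=\mu\Gamma(\mu^\beta r)$, $\mu>0$, solve $\Delta U+f(U)=0$. Let
$$\mathcal U=\{(u,s):s>0\}\cup\{(u,0):u>0\}.$$

\begin{lemma}\label{rad}
We have $(1+\beta)U_\mu'^2-U_\mu U_\mu''>0$. Each $(u,s)\in\mathcal U$ equals $(U_\mu(r),U_\mu'(r)^2)$ for exactly one $\mu>0$ and $r\ge0$. The function $\mu(u,s)$ is $C^1$, with $\mu_s>0$ for $s>0$. The function
$$\Theta(u,s)=\frac{U_\mu''(r)-U_\mu'(r)/r}{U_\mu'(r)^2}$$
is locally Lipschitz on $\mathcal U$ and $C^1$ where $u\ne0$. It equals $2/(m\mu)$ for $u\le0$. Finally, $s\Theta\to0$ as $(u,s)\to(u_0,0)$ with $u_0\le0$.
\end{lemma}

\begin{proof}
Let $D=(1+\beta)\Gamma'^2-\Gamma\Gamma''$. The equation gives $(r^2D)'=r(\Gamma'^2+\Gamma_+^{\gamma+1})$, and $D(0)=1/2$, so $D>0$. Put $\rho=\mu^\beta r$. The map
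$$(\mu,\rho)\mapsto(u,\sqrt s)=\big(\mu\Gamma(\rho),-\mu^{1+\beta}\Gamma'(\rho)\big)$$
has Jacobian $\mu^{1+\beta}D>0$. The ratio $\Gamma/|\Gamma'|^{1/(1+\beta)}$ decreases strictly from $+\infty$ to $-\infty$. So the map is a $C^1$ diffeomorphism of $(0,\infty)^2$ onto $\R\times(0,\infty)$, and $\partial\mu/\partial\sqrt s=-\mu^{-\beta}\Gamma'/D>0$.

We have $\Theta=\mu^{-1}(\Gamma''-\Gamma'/\rho)/\Gamma'^2$, where $\Gamma''$ is Lipschitz and is $C^1$ away from $\rho=R$. Near $\rho=0$, both $\Gamma$ and $\Theta$ are smooth in $\rho^2$, and $(\mu,\rho^2)\mapsto(u,s)$ is a local diffeomorphism. This proves the regularity. The value for $u\le0$ follows from $\Gamma=-m\log(\rho/R)$.

Finally $|s\Theta|\le C\mu^\gamma$, and $\mu\to0$ as $(u,s)\to(u_0,0)$ with $u_0\le0$. Indeed, if $\mu$ stayed away from $0$ then $\Gamma'(\rho)\to0$. Along a subsequence $\rho\to0$ or $\rho\to\infty$, and then $\liminf u>0$ or $u\to-\infty$.
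\end{proof}

\subsection{Comparison Along the Axis}
We use the similarity principle \cite{Vek}: if $\sigma\in W^{1,p}$, $p>2$, and $|\sigma_{\bar z}|\le C|\sigma|$ in a disc, then $\sigma=e^\varphi F$ with $\varphi$ continuous and $F$ holomorphic.

\begin{lemma}\label{axis}
The function $u$ has exactly one critical point $(0,t_*)$ in $\R^2_+$. It is a maximum, with value $u_*\ge1$. For all $t\ge0$,
\begin{gather}
(1+\beta)u_2^2-uu_{22}>0\quad\text{at }(0,t),\label{conc}\\
u(0,t)\le U_{u_*}(|t-t_*|).\label{below}
\end{gather}
\end{lemma}

\begin{proof}
With $z=x_1+ix_2$ and $s=|\nabla u|^2$, define
$$\sigma=u_{zz}-\Theta(u,s)\,u_z^2 .$$
On the set $E=\{u\le0,\ \nabla u=0\}$ we put $\sigma=u_{zz}$. By Lemma \ref{rad}, $\sigma$ is continuous on $\overline{\R^2_+}$. It does not vanish on $E$. Indeed, a point of $E$ lies on the wall or the axis and is not the origin, so there $\nabla u_1\ne0$ by Lemma \ref{sym}, while $\Delta u=0$.

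\medskip\noindent\textbf{Step I: $\sigma$ has no zeros.}
Away from $E$ we have $\sigma\in W^{1,p}_{\rm loc}$. Differentiating, and using $u_{z\bar z}=-f/4$ and $u_{\bar z\bar z}=\bar\sigma+\Theta u_{\bar z}^2$, we get, almost everywhere,
$$\sigma_{\bar z}=-4\Theta_su_z^3\,\bar\sigma-\tfrac14u_z\big[f'+s\Theta_u+s\Theta_s(s\Theta-f)-2f\Theta\big].$$
The bracket depends only on $(u,s)$. The same computation applies to $U_\mu$, for which $\sigma\equiv0$. Since these functions attain every $(u,s)\in\mathcal U$, the bracket vanishes for $u\neq0$, $s>0$. Thus $|\sigma_{\bar z}|\le C|\sigma|$ near each zero of $\sigma$.

On the wall $u_1=u_{11}=u_{22}=0$, so
$$\sigma=\tfrac14\Theta u_2^2-\tfrac i2u_{12}.$$
Here $\Theta>0$ because $u\le0$. Also $u_{12}\ne0$ except at the origin, where $u_2=v_0-1>0$. So $\sigma\ne0$ and $\re\sigma\ge0$ on the wall.

For large $r$ we have $u\le0$, $u_z^2\to-1/4$ and $u_{zz}=O(r^{-3})$. Moreover $\mu\le C(1+|u|)\le Cr$. Indeed, if $\mu$ is large and $s$ is near $1$, then either $\rho$ is small, which is excluded by $u\le0$, or $\rho$ is large, and then $|u|\ge\mu$. Hence $\Theta\ge1/(Cr)$ and $\re\sigma>0$ for large $r$.

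So $\sigma$ has winding number zero on the boundary of every large half-disc. By the similarity principle and connectedness, its zeros are isolated and have positive index. There are therefore none.

\medskip\noindent\textbf{Step II: Conclusion.}
On the axis $\sigma$ is real, and it is positive at the origin. So it is positive on the whole axis. The axis does not meet $E$, since there we would have $\sigma=u_{11}/2<0$. Let $U$ be the radial solution with the same values of $(u,s)$ as $u$ at $(0,t)$. We have $4\sigma=-f-2u_{22}+\Theta s$ and $2U''=-f+\Theta s$, so
\begin{equation}\label{key}
u_{22}<U''\qquad\text{on the axis}.
\end{equation}

All critical points of $u$ in $\R^2_+$ lie on the axis. At each of them $u>0$ and $u_{22}<U''=-f/2<0$. As $u_2(0)>0$ and $u_2\to-1$, there is exactly one. For $t>t_*$, the quantity $u_2^2/2+u_+^{\gamma+1}/(\gamma+1)$ has derivative $-u_{11}u_2<0$ and limit $1/2$. This gives $u_*\ge1$.

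Where $u>0$, \eqref{conc} follows from \eqref{key} and Lemma \ref{rad}. Where $u\le0$, it follows from $u_{22}=-u_{11}\ge0$ and $u_2\ne0$.

Since $\mu$ is constant along each radial solution, $\mu_u=-2\mu_sU''$. Hence along the axis
$$\frac{d\mu}{dt}=2\mu_su_2(u_{22}-U''),$$
so $\mu\ge\mu|_{t=t_*}=u_*$. As $\mu_s>0$, this says that $|u_2|$ is at least the slope of $U_{u_*}$ at the same height. Integrating from $t_*$ gives \eqref{below}.
\end{proof}

\section{The Linearised Problem}\label{S3}

\subsection{Known Solutions}
Translations and dilations give three solutions of $LJ=0$, namely
$$w,\qquad u_2,\qquad S=u+\beta\,x\cdot\nabla u .$$
The last two are even in $x_1$. On the wall $u_2=v-1$ and $S=-\kappa$. We also use the combination
$$Z=S+\frac\kappa{v_0-1}\,u_2,$$
which vanishes at the origin and satisfies $Z\le0$ on the wall.

\begin{lemma}\label{Z}
On the axis, $Z$ has simple zeros at $0$ and at some $T_0>0$. It is positive on $(0,T_0)$ and negative on $(T_0,\infty)$. The ratio $u_2/Z$ is strictly decreasing on both intervals, and positive on the second.
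\end{lemma}

\begin{proof}
On the axis, $u_2Z_2-Zu_{22}=(1+\beta)u_2^2-uu_{22}>0$ by \eqref{conc}. So $Z/u_2$ increases from $0$ on $(0,t_*)$. We have $Z=u_*>0$ at $t_*$, and $Z/u_2$ increases from $-\infty$ to $+\infty$ on $(t_*,\infty)$. All the assertions follow.
\end{proof}

\subsection{A Path of Eigenvalue Problems}
Let $\cH_\infty$ be the space of restrictions to $Q$ of even functions in $\dot H^1_0(\R^2_+)$. For $0\le T<\infty$, let $\cH_T$ consist of those which vanish on the slit $\{0\}\times(T,\infty)$. Thus $\cH_0$ corresponds to odd functions. These spaces embed compactly in $L^2(V\,dx)$. Put
$$N_T=\{0\}\times(0,T),\qquad\Sigma_T=\partial Q\setminus\overline{N_T},\qquad d\nu=|\partial_nw|\,d\ell,$$
where $d\ell$ is arc length. We orient the circle $\partial Q\cup\{\infty\}$ from the origin along the wall to $\infty$, and then down the axis. On the wall $d\nu=-v'\,dx_1$.

Let $\lambda_1\le\lambda_2\le\cdots$ be the min-max values on $\cH_T$ of
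$$\frac{\int_Q|\nabla\phi|^2+\tau\int_{N_T}\phi^2Z^{-1}\,d\nu}{\int_QV\phi^2},$$
where $(T,\tau)$ runs along the path
\begin{equation}\label{path}
\{(T,0):T_0\le T\le\infty\}\ \cup\ \{(T_0,\tau):\tau\ge0\}.
\end{equation}
Terms with a factor $\tau$ are absent when $\tau=0$. On $N_{T_0}$, the weight $|\partial_nw|/Z$ is at most $C/d$, where $d$ is the distance to the endpoints. Integrating $\nabla\phi$ along circular arcs centred at the endpoints shows that the boundary term is at most $C\tau\int|\nabla\phi|^2$.

The function $w$ is positive and solves $Lw=0$. So on $\cH_0$ the first eigenvalue is $1$, it is simple with eigenfunction $w$, and the second eigenvalue is larger than $1$. Along \eqref{path} we have $\lambda_1<1$, because $w$ has quotient $1$ and does not satisfy the natural boundary condition on $N_T$.

\begin{lemma}\label{cross}
At every point of the path \eqref{path}, $\lambda_2\ne1$.
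\end{lemma}

\begin{proof}
Suppose that $\lambda_2=1$, with eigenfunction $\phi$. Write $N=N_T$ and $\Sigma=\Sigma_T$. Then
$$L\phi=0\ \text{ in }Q,\qquad\phi=0\ \text{ on }\Sigma,\qquad\partial_n\phi=-\tau|\partial_nw|\,\phi/Z\ \text{ on }N .$$
Since $V$ is bounded, unique continuation holds for $L$, from open sets and from Cauchy data on a boundary segment. By Courant's argument, $\phi$ has exactly two nodal domains. Also $\phi\not\equiv0$ on $N$, since otherwise $\phi$ would be a multiple of $w$.

\medskip\noindent\textbf{Step I: Integral identities.}
The function $\phi$ is $C^1$ up to $\partial Q$, except at the endpoints of $N$. Near an endpoint, the even extension of $|\phi|$ satisfies $-\Delta|\phi|\le V|\phi|$ and vanishes on a segment issuing from that point. Hence $|\phi|\le Cd^{1/2}$. Rescaled Schauder estimates then give $|\nabla\phi|\le Cd^{-1/2}$.

Near infinity $\phi$ is harmonic. It is a series in $r^{-k}\sin k\vt$ with $k\geq1$, where $k$ is odd if $T=\infty$ and even if $T<\infty$. Let $b$ be the coefficient of $r^{-1}\sin\vt$, so that $b=0$ if $T<\infty$.

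Define the continuous function $\xi=\partial_n\phi/\partial_nw$ on $\Sigma$. It is not constant, since otherwise $\phi=\xi w$ by unique continuation. We apply Green's formula to $\phi$ and $w$, and to $\phi$ and $J=a_1u_2+a_2S$. The estimates above show that the endpoints of $N$ do not contribute and that all integrals converge absolutely. Since $S=-(1+\beta)r\sin\vt+O(1)$ at infinity, we obtain
\begin{gather}
\int_N\phi\,d\nu=0,\label{G1}\\
\int_\Sigma J\xi\,d\nu+\tau\int_N\frac JZ\,\phi\,d\nu=\frac\pi2(1+\beta)\,a_2b .\label{G2}
\end{gather}

\medskip\noindent\textbf{Step II: $\phi$ changes sign exactly once on $N$.}
Call a point of $\partial Q\cup\{\infty\}$ \emph{accessible} from an open set if it is the endpoint of an arc in that set. We use the following consequence of the Jordan curve theorem. If $\Omega,\Omega'\subset Q$ are disjoint, open and connected, then four boundary points cannot be accessible, in cyclic order, from $\Omega,\Omega',\Omega,\Omega'$.

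Suppose that $\pm\phi$ takes the signs $+,-,+$ at three points of $N$, in this order. We may assume that this holds for $\phi$. Then no point of $\Sigma\cup\{\infty\}$ is accessible from $\{\phi<0\}$. Hence $\xi\ge0$ on $\Sigma$. If $T=\infty$ we also have $b>0$, since otherwise the leading term of the series is negative along some ray in $Q$.

Take $J=Z$ in \eqref{G2}. By \eqref{G1},
$$\int_\Sigma Z\xi\,d\nu=\frac\pi2(1+\beta)b .$$
As $T\ge T_0$, we have $Z\le0$ on $\Sigma$, and $Z<0$ on the slit. If $T=\infty$ this contradicts $b>0$. If $T<\infty$ it forces $\xi=0$ on the slit, so that $\phi\equiv0$, again a contradiction.

In view of \eqref{G1}, after a change of sign there is $t_1\in(0,T)$ such that
\begin{equation}\label{pm}
\phi(0,t)\ge0\quad\text{for }t<t_1,\qquad\phi(0,t)\le0\quad\text{for }t>t_1 .
\end{equation}

\medskip\noindent\textbf{Step III: $\xi$ is nonincreasing along $\Sigma$.}
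Otherwise there are points $p_1$ before $p_2$ on $\Sigma$ and a number $k$ with $\xi(p_1)<k<\xi(p_2)$. The solution $\phi-kw$ is negative in $Q$ near $p_1$ and positive in $Q$ near $p_2$. Let $\Omega_1,\Omega_2$ be the corresponding nodal domains of $\phi-kw$.

Some point $p_3\in N$ with $\phi(p_3)<0$ lies on $\partial\Omega_1$. If not, $(\phi-kw)1_{\Omega_1}$ would belong to $\cH_0$ and have quotient $1$. It would then be a multiple of $w$, although it vanishes on $\Omega_2$. In the same way, some $p_4\in N$ with $\phi(p_4)>0$ lies on $\partial\Omega_2$. By \eqref{pm}, the points $p_1,p_2,p_3,p_4$ are in cyclic order. They are accessible from $\Omega_1,\Omega_2,\Omega_1,\Omega_2$, which is impossible.

\medskip\noindent\textbf{Step IV: The case $T=\infty$.}
Here $\tau=0$, and $\Sigma$ is parametrised by $v\in(0,v_0)$. As a function of $v$, $\xi$ is nondecreasing and not constant, so $\int_0^{v_0}(v-v_0/2)\,\xi\,dv>0$. Identity \eqref{G2} with $J=u_2$ reads $\int_0^{v_0}(v-1)\,\xi\,dv=0$. Since $v_0>2$, subtraction gives
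\begin{equation}\label{neg}
\int_\Sigma\xi\,d\nu<0 .
\end{equation}
Now \eqref{G2} with $J=S$ reads $-\kappa\int_\Sigma\xi\,d\nu=\frac\pi2(1+\beta)b$, so $b\ge0$. By \eqref{far},
$$\xi(x_1,0)=\frac{\pi b}{2P}\,x_1+O(x_1^{-1})\qquad\text{as }x_1\to\infty .$$
As $\xi$ is nonincreasing in $x_1$, it follows that $\xi\ge0$. This contradicts \eqref{neg}.

\medskip\noindent\textbf{Step V: The case $T<\infty$.}
Since $\int_\Sigma Z\,d\nu<0$, we can choose $\theta\in\R$ so that $J=u_2+\theta Z$ satisfies $\int_\Sigma J\,d\nu=0$. For $p\in\Sigma\cup\{\infty\}$, let $h(p)$ be the integral of $J\,d\nu$ along $\Sigma$ from the origin to $p$. We claim that $h>0$.

On the wall, $J$ is an affine function of $v$, positive at the origin. On the slit, $J=Z(u_2/Z+\theta)$, where $Z<0$ and $u_2/Z$ is positive and strictly increasing in the direction of travel. So on each of the two pieces, $J$ has at most one zero, at which it passes from positive to negative. As $h$ vanishes at both ends of $\Sigma$, it suffices to check that $h(\infty)>0$. If $\theta\ge0$, this holds because $J<0$ on the slit. If $\theta<0$, then $J\ge u_2$ on the wall, and
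$$h(\infty)\ge\int_0^{v_0}(v-1)\,dv=\tfrac12v_0(v_0-2)>0 .$$
This proves the claim.

By Step III, for $\inf\xi<k<\sup\xi$ the set $\{\xi>k\}$ is an initial arc of $\Sigma$, ending at a point $p_k\in\Sigma\cup\{\infty\}$. Since $\int_\Sigma J\,d\nu=0$, Fubini's theorem gives
$$\int_\Sigma J\xi\,d\nu=\int_{\inf\xi}^{\sup\xi}h(p_k)\,dk>0 .$$
If $\tau>0$, then $T=T_0$, and $J/Z$ is decreasing in $t$ on $N$ by Lemma \ref{Z}. By \eqref{G1} and \eqref{pm},
$$\int_N\frac JZ\,\phi\,d\nu=\int_N\Big(\frac JZ-\frac JZ(0,t_1)\Big)\phi\,d\nu\ge0 .$$
So the left side of \eqref{G2} is positive, while its right side is zero.
\end{proof}

\begin{theorem}\label{nondeg}
For every nonzero solution of \eqref{P}, the form $\int|\nabla\phi|^2-V\phi^2$ on $\dot H^1_0(\R^2_+)$ has Morse index one and kernel $\R w$. On even functions it has one negative direction and no kernel.
\end{theorem}

\begin{proof}
The odd functions were dealt with before Lemma \ref{cross}. For the even ones we must show that $\lambda_2>1$ at $(T,\tau)=(\infty,0)$.

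We have $\bigcap_{T'>T}\cH_{T'}=\cH_T$. Also $\bigcup_{T'<T}\cH_{T'}$ is dense in $\cH_T$, including for $T=\infty$, because points have zero capacity. With the compact embedding, this shows that $\lambda_2$ is continuous in $T$. It is continuous in $\tau$ because the boundary term is a bounded form. As $\tau\to\infty$, it increases to the second eigenvalue on $\cH_0$, which exceeds $1$. By Lemma \ref{cross}, $\lambda_2>1$ along the whole path.
\end{proof}

\section{The Full Family}\label{S4}

\subsection{Compactness}

\begin{lemma}\label{comp}
Let $\psi_n$ be nonzero even solutions of \eqref{P} with parameters $(\gamma_n,\kappa_n)\to(\gamma,\kappa)$ in $[1,\infty)\times[0,\infty)$. Then a subsequence converges in $C^1(\overline{\R^2_+})$ to a nonzero even solution with parameters $(\gamma,\kappa)$.
\end{lemma}

\begin{proof}
The profile $\Gamma$ depends continuously on $\gamma$, and the constants below are independent of $n$. By \eqref{below} at $t=0$ and $u_*\ge1$, we have $\Gamma(u_*^\beta t_*)\ge-\kappa_n$, so $t_*\le C$. Let $\Gamma(R_1)=-1$ and $t=t_*+R_1u_*^{-\beta}$. Then \eqref{below} gives
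$$0<\psi_n(0,t)\le-u_*+t+\kappa_n,$$
so $u_*\le C$. Also by \eqref{below}, the cores lie in a fixed strip $\{x_2<C_0\}$. Thus $\psi_n$ is uniformly bounded on its core, and hence everywhere. A subsequence converges in $C^2_{\rm loc}(\overline{\R^2_+})$ to some $\psi$, which is nonincreasing in $x_1>0$.

It remains to bound the width of the cores. As $x_1\to\infty$, the translates of $\psi$ converge in $C^2_{\rm loc}$ to a bounded function $\bar\psi(x_2)$ with
$$-\bar\psi''=f(\bar u),\qquad\bar u=\bar\psi-x_2-\kappa,\qquad\bar\psi(0)=0 .$$
For each $n$, the linearised form is nonnegative on $C_c^\infty(Q)$. We apply Fatou's lemma to both limits and use long cut-offs in $x_1$. This gives
$$\int_0^\infty\eta'^2-f'(\bar u)\eta^2\ge0\qquad\text{for all compactly supported }\eta\in H^1_0(0,\infty).$$
For $\eta=\bar u_+$ the integral equals $(1-\gamma)\int\bar u_+^{\gamma+1}\le0$. So $\bar u_+$ minimises the form, and solves $\eta''+f'(\bar u)\eta=0$ on $(0,\infty)$. Having compact support, it is zero. Hence $\bar\psi$ is affine, and so $\bar\psi=0$.

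Consequently there is $\ell$ such that $\partial_2\psi_n<1/2$ on $\{\ell\}\times[0,C_0]$ for large $n$. This segment misses the core, so by Lemma \ref{sym} the cores lie in $[-\ell,\ell]\times[0,C_0]$. Then $\psi_n=G\omega_n$ converges in $C^1(\overline{\R^2_+})$. The limit is nonzero because $u_*\ge1$.
\end{proof}

\subsection{Continuation}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\psi^0$ be a nonzero even solution with parameters $(\gamma_0,\kappa_0)$ and potential $V^0$. Choose a half-disc $D$ such that $\psi^0\le x_2/2$ outside $D$. On the even functions of $C(\overline D)$, consider
$$\mathcal F(\psi,\gamma,\kappa)=\psi-G\big[1_D(\psi-x_2-\kappa)_+^\gamma\big].$$
The operator $G:L^2(D)\to C(\overline D)$ is compact. Since $\{\psi^0=x_2+\kappa_0\}$ is a null set, the associated potential tends to $V^0$ in $L^2(D)$ as $(\psi,\gamma,\kappa)\to(\psi^0,\gamma_0,\kappa_0)$. This holds for $\gamma_0=1$ too. Therefore, as all arguments approach that point,
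$$\mathcal F(\psi,\gamma,\kappa)-\mathcal F(\tilde\psi,\gamma,\kappa)=(I-GV^0)(\psi-\tilde\psi)+o(\|\psi-\tilde\psi\|_\infty).$$
By Theorem \ref{nondeg}, $I-GV^0$ is invertible. The contraction principle gives exactly one zero of $\mathcal F$ near $\psi^0$ for each nearby $(\gamma,\kappa)$, depending continuously on the parameters. Its extension to $\R^2_+$ is close to $\psi^0$ in $C^1(\overline{\R^2_+})$. So it is smaller than $x_2$ outside $D$, and it solves \eqref{P}. Conversely, every even solution which is $C^1$-close to $\psi^0$ is a zero of $\mathcal F$.

Together with Lemma \ref{comp}, this shows that the number of nonzero even solutions is finite and locally constant on $[1,\infty)\times[0,\infty)$. It is therefore constant.

At $(\gamma,\kappa)=(1,0)$ the number is one, by Burton \cite{Bur}. We recall the reason. The function $z=\psi/x_2$, regarded as a function of $(x_1,x')\in\R\times\R^3$ with $|x'|=x_2$, is the Newtonian potential of $(z-1)_+$ in $\R^4$. The argument of Lemma \ref{sym}, applied in every direction, shows that $z$ is radial and decreasing. So $z-1$ is a multiple of $J_1(r)/r$ up to the first zero $j_{1,1}$ of the Bessel function $J_1$, and $z=(j_{1,1}/r)^2$ beyond it. Matching derivatives fixes the multiple, and gives the Chaplygin--Lamb dipole.

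With Lemma \ref{sym} and the scaling \eqref{scale}, this proves (a). Part (b) is Theorem \ref{nondeg}. Part (c) follows from Lemmas \ref{sym} and \ref{axis}, since $u=-\kappa$ on the wall and $u_2(0)>0$. The same expansion of $\mathcal F$ shows that $\partial_\kappa\psi=-(I-GV)^{-1}GV$ exists and is continuous. If $j<\gamma$, then $\mathcal F$ is $C^j$ in $(\psi,\kappa)$, and (d) follows.
\end{proof}

\section{Concentrated Pairs, Mass and Impulse}\label{S5}

\subsection{Expansion of the Speed}

\begin{proof}[Proof of Theorem \ref{T2}]
We regard $y=(x-qe_2)/\ve$ as a complex variable, with polar coordinates $(r,\vt)$, and let $B=\{|y|<2R\}$. Put
$$\mathcal N\omega=-\frac1{2\pi}\int_B\log|y-z|\,\omega(z)\,dz,\qquad
\mathcal R_\delta\omega=\frac1{2\pi}\int_B\log\Big|1-\frac{i\delta}2(y-\bar z)\Big|\,\omega(z)\,dz .$$
We look for $u$, even in $y_1$, and for numbers $a,b$, such that $\omega=u_+^\gamma$ satisfies
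\begin{equation}\label{sys}
u=\mathcal N\omega+\mathcal R_\delta\omega-ay_2-b\ \text{ in }B,\qquad\int_B\omega=2\pi m,\qquad\int_By_2\,\omega=0 .
\end{equation}
This makes sense for small $\delta$ of either sign. At $\delta=0$ it is solved by $(u,a,b)=(\Gamma,0,-m\log R)$. For $\delta>0$, a nearby solution with $a>0$ gives a pair with
\begin{equation}\label{back}
\Psi=\mathcal N\omega+\mathcal R_\delta\omega+m\log2q',\qquad c=a/\ve,\qquad\kappa=m\log2q'-cq+b .
\end{equation}
Indeed, $\Psi-cx_2-\kappa$ is negative on $\partial B$, on the wall and at infinity, and hence everywhere outside $B$.

\medskip\noindent\textbf{Step I: The linearisation at $\delta=0$.}
This is the Fredholm operator of index zero
$$(\phi,\dot a,\dot b)\mapsto\Big(\phi-\mathcal N(V_0\phi)+\dot ay_2+\dot b,\ \int V_0\phi,\ \int y_2V_0\phi\Big).$$
An element of its kernel extends to a solution of $\Delta\phi+V_0\phi=0$ in $\R^2$ with $\phi+\dot ay_2+\dot b\to0$ at infinity. The regular solution in Fourier mode $0$ is $\Gamma+\beta r\Gamma'$, which is unbounded. So this mode vanishes and $\dot b=0$. Mode $1$ is a multiple of $\partial_2\Gamma$, so $\dot a=0$, and the last constraint makes the multiple zero.

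In mode $k\ge2$, let $\zeta_k$ be the regular solution which is positive near $0$, and let $p=-\Gamma'$. Then
$$\big(rp^2(\zeta_k/p)'\big)'=(k^2-1)\,p\,\zeta_k/r .$$
So $\zeta_k/p$ is positive and increasing, and $\zeta_k$ grows like $r^k$. Thus the kernel is trivial. The case $k=2$ also shows that $\zeta$ in \eqref{zeta} exists and is positive. Integrating $(r^3\zeta'-2r^2\zeta)'=-r^3V_0\zeta$ gives
$$\Lambda=\frac14\int_0^Rr^3V_0\,\zeta\,dr>0 .$$

\medskip\noindent\textbf{Step II: Analytic dependence.}
Since $f$ is not analytic at $0$, we fix the free boundary by a change of variables. Let $\chi$ be a radial cut-off, equal to $1$ near $r=R$ and supported in $R/2<r<3R/2$. For small $\phi\in W^{2,4}(B)$, even in $y_1$, set
$$\Phi=\mathrm{id}-\chi\phi\,\frac{\nabla\Gamma}{|\nabla\Gamma|^2},\qquad\tilde u=\Gamma+(1-\chi)\phi,\qquad u=\tilde u\circ\Phi^{-1}.$$
The first equation in \eqref{sys} is equivalent to its restriction to $\partial B$ together with $\Delta u+u_+^\gamma=0$ in $B$. We compose the latter with $\Phi$, and change variables by $\Phi$ in all the integrals.

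The resulting map is real analytic in $(\phi,a,b,\delta)$, with values in $L^4(B)\times W^{7/4,4}(\partial B)\times\R^2$. Indeed, $\tilde u_+^\gamma$ depends on $\phi$ only where $\Gamma$ is bounded away from $0$. The coefficients of the transformed Laplacian are rational in $D\Phi$, which lies in the algebra $W^{1,4}$. The integral kernels are evaluated away from their singularities.

To first order $u=\Gamma+\phi$, so the linearisation is equivalent to that of Step I. The analytic implicit function theorem gives $\phi,a,b$ as analytic functions of $\delta$. The system is invariant under $(y_2,\delta,a)\mapsto(-y_2,-\delta,-a)$. Hence $a$ is odd in $\delta$ and $b$ is even.

\medskip\noindent\textbf{Step III: The coefficients.}
By the mean value property,
$$\mathcal R_\delta\Gamma_+^\gamma=m\log\Big|1-\frac{i\delta y}2\Big|=\frac m2\delta y_2+\frac m8\delta^2r^2\cos2\vt+O(\delta^3).$$
Solving at first and second order, we find
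$$a=\frac m2\delta+O(\delta^3),\qquad b=-m\log R+O(\delta^4),\qquad\phi=\frac m8\delta^2\zeta\cos2\vt+O(\delta^3).$$
In particular $\|\omega-\Gamma_+^\gamma\|_\infty\le C\delta^2$. The moments $\mu_k=\int y^k\omega$ satisfy
$$\mu_0=2\pi m,\qquad\mu_1=0,\qquad\mu_2=\frac{\pi m\Lambda}2\delta^2+O(\delta^3),\qquad|\mu_k|\le C^k\delta^2\quad(k\ge3).$$
Since $\int\omega\,\partial_2u=\int\omega\,\partial_2\mathcal N\omega=0$, equation \eqref{sys} gives
$$\mu_0\,a=\frac\delta{4\pi}\re\iint\frac{\omega(y)\,\omega(z)}{1-\frac{i\delta}2(y-\bar z)}\,dy\,dz=\frac\delta{4\pi}\Big(\mu_0^2-\frac{\delta^2}2\mu_0\mu_2+O(\delta^5)\Big).$$
As $a$ is odd and analytic, $a=\frac{m\delta}2\,\mathcal C(\delta^2)$ with $\mathcal C(\delta^2)=1-\frac\Lambda8\delta^4+O(\delta^6)$. The formulas for $c$ and $\kappa$ follow from \eqref{back}. The function $\ve g$ is holomorphic in $q'$ for large $|q'|$ and is $O(|q'|^{-5})$, so Cauchy's estimates give \eqref{gb}.

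\medskip\noindent\textbf{Step IV: The remainder.}
Let $\varphi_\delta=\mathcal N(\omega-\Gamma_+^\gamma)$. In the variable $X=x/\ve$,
$$\psi_{q'}(X)=\varphi_\delta(X-q'e_2)-\varphi_\delta(\bar X-q'e_2).$$
The density of $\varphi_\delta$ has zero integral and is supported in $B$, so $\|\varphi_\delta\|_{C^1(\R^2)}\le C\delta^2$.

Let $\gamma>2$. By \eqref{sys}, $u-\Gamma=O(\delta^2)$ in $C^1(\overline B)$. The same then holds for $\omega-\Gamma_+^\gamma$, so $\|\varphi_\delta\|_{C^2(\R^2)}\le C\delta^2$. The $C^2$ implicit function theorem applies directly to \eqref{sys} in $C(\overline B)$. It shows that $\partial_\delta\varphi_\delta$ and $\partial_\delta^2\varphi_\delta$ are bounded in $C^1(\R^2)$. Since $\partial_{q'}\delta=-\delta^2$, the chain rule gives the bounds on $\partial_{q'}\psi_{q'}$ and $\partial_{q'}^2\psi_{q'}$.
\end{proof}

\subsection{Prescribed Mass and Impulse}

\begin{proof}[Proof of Corollary \ref{C}]
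(a) Let $M(\kappa)$ and $P(\kappa)$ be the mass and impulse of the even solution of \eqref{P}, and put $d=PM^{\beta-1}$. Under \eqref{scale} the mass is multiplied by $\mu$ and the impulse by $\ve\mu^{1-\beta}$. By Theorem \ref{T1}, it is enough to show that $d$ increases strictly to $\infty$; then $d_*=d(0)$. It is unbounded by Theorem \ref{T2}.

On the even functions of $L^2(V\,dx)$, consider the self-adjoint operator $\mathcal A=GV-I$. By Theorem \ref{nondeg}, the form $[\phi,\eta]=\int V\eta\,\mathcal A\phi$ is nondegenerate and has exactly one positive direction. With a dot denoting $\partial_\kappa$, we have
$$\mathcal A\dot u=1,\qquad\mathcal AS=\kappa+(1+\beta)x_2 .$$
In particular $\dot u$ and $S$ are linearly independent. From $VS=\gamma\omega+\beta x\cdot\nabla\omega$ we get $\int VS=M$ and $\int x_2VS=(1-\beta)P$. Hence
$$[\dot u,\dot u]=\dot M,\qquad[\dot u,S]=M=\kappa\dot M+(1+\beta)\dot P,\qquad[S,S]=\kappa M+(1-\beta^2)P .$$
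For $\kappa>0$ and $\beta\le1$ we have $[S,S]>0$. The form is then negative definite on the orthogonal complement of $S$, which gives $[\dot u,\dot u][S,S]<[\dot u,S]^2$. Therefore
$$(1+\beta)\big(M\dot P-(1-\beta)P\dot M\big)=M^2-\dot M\big(\kappa M+(1-\beta^2)P\big)>0,$$
that is, $\dot d>0$.

(b) By \cite[Theorems 1.1 and 1.2]{AJQZ}, maximisers exist, have compact support, and solve \eqref{main} with $\gamma=1$, $\ve^{-2}=\lambda$ and some $c>0$, $\kappa\ge0$. Moreover, either they are the translates of one Chaplygin--Lamb dipole, or they all have mass exactly $\nu$. In the second case we apply (a).

(c) By \cite{ACJSW}, see also \cite[Theorem 1.1]{QSW}, maximisers exist, have compact support, and solve \eqref{main} with $\gamma=1/(p-1)$, $\kappa=0$, and constants $\ve,c>0$ depending only on $p$. Since $\gamma\ge1$, Theorem \ref{T1} applies.
\end{proof}

\end{document}
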